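\documentclass[11pt,a4paper,oneside]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{assumption}[thm]{Assumption}
\newtheorem{question}[thm]{Question}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\newtheorem{corx}[thmx]{Corollary}

\DeclareMathOperator{\Isom}{Isom}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Ent}{Ent}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Prb}{\mathbf{P}}
\newcommand{\Ex}{\mathbf{E}}
\newcommand{\calh}{\mathcal{H}}
\newcommand{\calt}{\mathcal{T}}
\newcommand{\eps}{\varepsilon}

\title[$C^\ast$-simplicity and selflessness in non-positive curvature]{$C^\ast$-simplicity and selflessness of discrete isometry groups of $\CAT(0)$ spaces}
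\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that a non-trivial discrete group of isometries of a proper cocompact $\CAT(0)$ space is $C^\ast$-simple if and only if its amenable radical is trivial, and that its reduced $C^\ast$-algebra is then selfless. This applies to $\CAT(0)$ groups, to non-uniform $\CAT(0)$ lattices, and to all of their subgroups. We also show that the hypothesis on the space cannot be dropped, even for locally finite $2$-complexes.
\end{abstract}
\maketitle

\section{Introduction}

Let $X$ be a proper $\CAT(0)$ space. We say $X$ is \emph{cocompact} if $\Isom(X)$ acts cocompactly on it. A discrete group $\Gamma$ is \emph{$C^\ast$-simple} if its reduced $C^\ast$-algebra $C^\ast_r(\Gamma)$ is simple. This forces the \emph{amenable radical} of $\Gamma$, its largest amenable normal subgroup, to be trivial. Le Boudec \cite{LB2} showed that the converse fails in general.

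Following Robert \cite{Ro}, we say $C^\ast_r(\Gamma)$ is \emph{selfless} if its diagonal embedding into an ultrapower extends to a trace-preserving embedding of $C^\ast_r(\Gamma\ast\ZZ)$. Selflessness implies simplicity, strict comparison, and stable rank one \cite[Theorem~3.1]{Ro}. Whether $C^\ast$-simplicity implies selflessness is open \cite[Problem~XCI]{STW}. For a proper cocompact $X$ we are led to two questions.
\begin{enumerate}[label=(Q\arabic*)]
\item Which discrete subgroups of $\Isom(X)$ are $C^\ast$-simple?
\item Which of them have a selfless reduced $C^\ast$-algebra?
\end{enumerate}

Hughes \cite[Theorem~B]{Hu} answered (Q1) for uniform lattices in $\Isom(\EE^n)\times\Aut(\calt)$, with $\calt$ a tree. There $C^\ast$-simplicity is equivalent to irreducibility, to faithfulness on $\calt$, and to the absence of virtual fibring. He asked for an answer for all $\CAT(0)$ lattices \cite[Question~9.3]{Hu}.

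For uniform lattices, triviality of the amenable radical is sufficient by known results. Indeed, their amenable subgroups are finitely generated and virtually abelian \cite{AB}, so \cite[Theorem~1.7]{BKKO} applies. As Kar and Sageev \cite{KS} point out, this argument is lost when there are infinite locally finite subgroups, which is typical for non-uniform lattices. Other known cases include linear groups \cite[Theorem~1.6]{BKKO}, groups of general type on affine buildings \cite{CLB}, and groups with rapid decay \cite{BGK}.

Less is known about (Q2). After the breakthrough \cite{AGKP}, selflessness was proved for acylindrically hyperbolic groups with trivial finite radical by Ozawa \cite{Oz}, and for linear groups with trivial amenable radical by Vigdorovich \cite{Vi}. See \cite{MWY} for $\CAT(0)$ boundary actions with contracting isometries. Le Bars, Leibtag, and Vigdorovich \cite{LLV} treated type-preserving uniform lattices on $\widetilde A_2$-buildings, and those acting freely on $\widetilde C_2$-buildings. Bell \cite{Be} showed that selflessness is a commensurability invariant of icc groups.

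Our main result answers both questions in full.

\begin{thmx}\label{thm.main}
Let $X$ be a proper cocompact $\CAT(0)$ space and let $\Gamma\leq\Isom(X)$ be a non-trivial discrete subgroup. The following are equivalent:
\begin{enumerate}
\item the amenable radical of $\Gamma$ is trivial;
\item $\Gamma$ is $C^\ast$-simple;
\item $C^\ast_r(\Gamma)$ is selfless.
\end{enumerate}
In this case $C^\ast_r(\Gamma)$ has strict comparison and stable rank one.
\end{thmx}

The group $\Gamma$ need not be a lattice or finitely generated, and it may fix points at infinity. The implication (1)$\Rightarrow$(3) appears to be new already for $\CAT(0)$ groups. Its proof needs neither a rank-one isometry nor a free subgroup, so it does not depend on rank rigidity or the Tits alternative.

For lattices in products we obtain the following extension of Hughes' characterisation. It makes no claim about fibring.

\begin{corx}\label{cor.lattices}
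Let $Z$ be an unbounded proper $\CAT(0)$ space without Euclidean factor. Let $L\leq\Isom(Z)$ be a closed subgroup acting cocompactly, minimally, and without fixed point at infinity. For a lattice $\Gamma<\Isom(\EE^n)\times L$, uniform or not, the following are equivalent:
\begin{enumerate}
\item $\Gamma$ acts faithfully on $Z$;
\item $\Gamma$ is $C^\ast$-simple;
\item $C^\ast_r(\Gamma)$ is selfless.
\end{enumerate}
If $Z$ is irreducible and $\Gamma$ is finitely generated, these are also equivalent to:
\begin{enumerate}[resume]
\item no finite index subgroup of $\Gamma$ is a direct product of two infinite groups.
\end{enumerate}
\end{corx}

One might hope that Theorem~\ref{thm.main} holds for all proper $\CAT(0)$ spaces, or at least the finite dimensional ones. It does not.

\begin{thmx}\label{thm.example}
There is a finitely generated group with trivial amenable radical which is not $C^\ast$-simple and acts properly on a locally finite $2$-dimensional $\CAT(0)$ complex made of isometric Euclidean triangles.
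\end{thmx}

The group is one of Le Boudec's, and our contribution is the complex. These groups have no proper action on a finite dimensional $\CAT(0)$ cube complex \cite{LB1}.

In Section~\ref{sec.boundary} we build a $\Gamma$-boundary $\Omega$ out of convex functions. In Section~\ref{sec.simple} we prove that $\Omega$ is topologically free. If it were not, an entropy argument would produce finite subgroups of $\Gamma$ too large to fit in $X$. In Section~\ref{sec.selfless} we verify a criterion of Ozawa for selflessness, using random elements of $\Gamma$. The exponential bound on the growth of $X$ puts these elements in general position, and so replaces the Zariski topology of the linear case. Corollary~\ref{cor.lattices} and Theorem~\ref{thm.example} are proved in Section~\ref{sec.examples}.

\section{Preliminaries}

We collect the results that we will quote. Section~\ref{sec.pre.bdy} concerns boundaries, Section~\ref{sec.pre.self} selflessness, and Section~\ref{sec.pre.cat} $\CAT(0)$ spaces.

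\subsection{Boundaries}\label{sec.pre.bdy}
A \emph{$\Gamma$-boundary} is a minimal strongly proximal compact $\Gamma$-space $\Omega$. For $U\subseteq\Omega$ and $N\leq\Gamma$, we write $N_U$ for the pointwise stabiliser of $U$ in $N$. Open subsets of $\Omega$ are always taken to be non-empty. We say $\Omega$ is \emph{topologically free} if $\Gamma_U=1$ for all open $U$.
\begin{enumerate}[label=(B\arabic*)]
\item Every non-empty compact convex $\Gamma$-space contains a $\Gamma$-boundary \cite[Theorem~III.2.3]{Gl}.\label{B1}
\item A group with a topologically free boundary is $C^\ast$-simple \cite{KK}.\label{B2}
\item A linear group with trivial amenable radical is $C^\ast$-simple \cite[Theorem~1.6]{BKKO}.\label{B3}
\item If $\Gamma$ is $C^\ast$-simple, $A\leq\Gamma$ is amenable, and $P\subseteq\Gamma\setminus\{1\}$ is finite, then some conjugate of $A$ is disjoint from $P$ \cite[Theorem~1.1]{Ke}.\label{B4}
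\end{enumerate}

\begin{lemma}\label{lem.bdy}
Let $U$ be an open subset of a $\Gamma$-boundary $\Omega$.
\begin{enumerate}
\item For each $l$ there is a finite $F_0\subseteq\Gamma$ such that any $l$ points of $\Omega$ are moved into $U$ by a single element of $F_0$.
\item For each $\delta>0$ there is a finitely supported probability measure $\kappa$ on $\Gamma$ with $\kappa\{u: uf\in U\}\geq1-\delta$ for all $f\in\Omega$.
\end{enumerate}
\end{lemma}
\begin{proof}
The orbit closure of any probability measure on $\Omega$ contains every Dirac mass. For (1), apply this to averages of $l$ Dirac masses and use compactness of $\Omega^l$. For (2), take a continuous $0\leq\varphi\leq 1_U$ with maximum $1$. Every probability measure gives some translate of $\varphi$ integral greater than $1-\delta/2$. By the minimax theorem, some convex combination of translates of $\varphi$ is at least $1-\delta$ everywhere.
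\end{proof}

\subsection{A criterion for selflessness}\label{sec.pre.self}
Let $\lambda$ be the left regular representation and $\tau$ the canonical trace. The following criterion is due to Ozawa \cite{Oz}, and we recall his argument.

\begin{prop}\label{prop.ozawa}
Let $\Gamma$ be countable and non-trivial. Suppose $(T_l)$ is a bounded sequence of operators on $\ell^2(\Gamma)$ such that, for all $a\in\Gamma$,
\[\|T_l^\ast\lambda(a)T_l-\tau(\lambda(a))\|\to0,\qquad T_l^\ast\delta_a\to0,\qquad \operatorname{dist}(T_l+T_l^\ast,C^\ast_r(\Gamma))\to0.\]
Then $C^\ast_r(\Gamma)$ is selfless.
\end{prop}
\begin{proof}
Put $A=C^\ast_r(\Gamma)$. In an ultrapower of $B(\ell^2\Gamma)$ the sequence defines an isometry $T$ with $T^\ast aT=\tau(a)$ for all $a\in A$. The universal $C^\ast$-algebra for these relations is the reduced free product of $A$ with the Toeplitz algebra \cite[Theorem~4.6.6, Example~4.6.11]{BO}. By the second condition, the vector state of $\delta_1$ pulls back to the free product state. By the third, we obtain by restriction a trace-preserving embedding of the reduced free product of $A$ with a semicircular element into the ultrapower of $A$, extending the diagonal embedding. This implies selflessness by \cite[Theorem~2.6]{Ro}.
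\end{proof}

\subsection{Non-positive curvature}\label{sec.pre.cat}
Let $Y$ be a proper $\CAT(0)$ space with base point $o$. An action on $Y$ is \emph{minimal} if it preserves no proper non-empty closed convex subset. An isometry is \emph{elliptic} if it fixes a point. For a finite set $Q$ of isometries, put $D_Q(x)=\max_{g\in Q}d(gx,x)$. We call a function \emph{proper} if it tends to $+\infty$ at infinity. An isometry preserving a proper continuous convex function fixes the circumcentre of its set of minima.

For $x\in Y$ put $h_x(p)=d(x,p)-d(x,o)$. We identify $\overline Y=Y\cup\partial Y$ with the closure of $\{h_x\}$ under pointwise convergence. Its closed convex hull $\calh(Y)$ is compact, and consists of the barycentres of the probability measures on $\overline Y$. Isometries act affinely on $\calh(Y)$ by $(gf)(p)=f(g^{-1}p)-f(g^{-1}o)$.

Now suppose that $Y$ embeds isometrically in a proper cocompact $\CAT(0)$ space $X$. Then $Y$ has finite telescopic dimension and $\partial Y$ is finite dimensional \cite[\S2.1]{CL}, and the following hold.
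\begin{enumerate}[label=(C\arabic*)]
\item A group with no fixed point in $\partial Y$ acts minimally on some non-empty closed convex subset \cite[Proposition~1.8(ii)]{CL}.\label{C1}
\item If $\Isom(Y)$ acts minimally, then $\partial D\neq\partial Y$ for every non-empty closed convex $D\subsetneq Y$ \cite[Proposition~1.8(iv)]{CL}.\label{C2}
\item If $\Isom(Y)$ acts minimally, $Y$ is not a point, and $\overline Y$ contains an affine function, then $Y$ has a Euclidean factor \cite[Proposition~4.8]{CL}.\label{C3}
\item If non-empty closed convex sets $D_1\supseteq D_2\supseteq\cdots$ have empty intersection, then $\bigcap\partial D_n$ contains a point fixed by every isometry preserving $\bigcap\partial D_n$ \cite[Proposition~3.2]{CM1}.\label{C4}
\item There is $\eps>0$ such that, if $Q$ is a finite subset of a discrete subgroup of $\Isom(X)$ and $\inf_XD_Q<\eps$, then $\langle Q\rangle$ is virtually nilpotent \cite[Corollary~11.17]{BGT}.\label{C5}
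\end{enumerate}
Moreover, for each fixed $\eta>0$, a ball of radius $R\geq1$ in $X$ or $Y$ is covered by $e^{O(R)}$ balls of radius $\eta$. In particular, orbits of discrete subgroups of $\Isom(X)$ grow at most exponentially.

\begin{lemma}\label{lem.net}
For $R\geq1$ and $0<\eta\leq R$ there is a finite $\Sigma\subseteq Y$ such that every $h\in\overline Y$ is within $\eta$ of some $h_y$, $y\in\Sigma$, uniformly on $B(o,R)$. We may take $\log|\Sigma|=O(R^2)$ if $\eta$ is fixed, and $\log|\Sigma|=O(R)$ if $\eta/R$ is fixed.
\end{lemma}
\begin{proof}
Let $\rho=R^2/\eta$. If $d(o,x)\geq\rho$, let $x'\in[o,x]$ be at distance $\rho$ from $o$. For $p\in B(o,R)$, the $\CAT(0)$ inequality gives $d(p,x')^2\leq\rho^2+2\rho h_x(p)+R^2$. Hence $0\leq h_{x'}(p)-h_x(p)\leq R^2/2\rho=\eta/2$. The same holds for $x\in\partial Y$ by passing to the limit. Take $\Sigma$ to be a $\min(1,\eta/4)$-net in $B(o,\rho)$.
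\end{proof}

\section{A boundary of convex functions}\label{sec.boundary}

In Section~\ref{sec.model} we replace $X$ by a space on which $\Gamma$ has no fixed point at infinity. In Section~\ref{sec.convex} we study convex functions and random walks on its factors. In Section~\ref{sec.omega} we define $\Omega$.

The implications (3)$\Rightarrow$(2)$\Rightarrow$(1) of Theorem~\ref{thm.main} are known, so we assume (1). The identity component of $\Isom(X)$ has a largest compact normal subgroup, and the quotient by it is a Lie group. This compact subgroup is normal in $\Isom(X)$, and so it meets $\Gamma$ trivially. Dividing by it, and replacing $X$ by its fixed point set, we arrive at the following setting.

\begin{assumption}
In Sections~\ref{sec.boundary}--\ref{sec.selfless}, $G$ is a second countable locally compact group acting continuously, properly, and cocompactly on a proper $\CAT(0)$ space $X$. The identity component $G^0$ is a Lie group with no non-trivial compact normal subgroup. The subgroup $\Gamma\leq G$ is discrete and non-trivial, with trivial amenable radical.
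\end{assumption}

\subsection{Removing fixed points at infinity}\label{sec.model}
We use the transverse spaces of \cite{Le,CM3}. Actions on products are always diagonal.

\begin{prop}\label{prop.model}
There are isometric actions of $\Gamma$ on a Euclidean space $E$ and on proper $\CAT(0)$ spaces $Y_1,\dots,Y_r$, with $r\geq1$, such that $Y=Y_1\times\dots\times Y_r$ satisfies the following.
\begin{enumerate}
\item $E\times Y$ embeds isometrically in $X$, and $\inf_XD_Q\leq D_Q(p)$ for all finite $Q\subseteq\Gamma$ and all $p\in E\times Y$.
\item Each $Y_i$ is unbounded, has no Euclidean factor, and has no non-trivial $\Gamma$-equivariant product splitting. The action on $Y_i$ is minimal and has no fixed point at infinity.
\item The stabiliser $\Gamma_y$ is amenable for every $y\in Y$.
\end{enumerate}
\end{prop}
The embedding in (1) is not required to be equivariant.
\begin{proof}
Consider all actions on products $E\times Y$ satisfying (1), with $E$ Euclidean and $Y$ proper $\CAT(0)$. One is given by $Y=X$ and $E$ a point. Flats in $X$ have bounded dimension, so we may choose one with $\dim E$ maximal.

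Suppose $\Gamma$ fixes $\xi\in\partial Y$. On the set of rays $\rho\colon[t_0,\infty)\to Y$ asymptotic to $\xi$, with $t_0$ arbitrary, take the pseudometric $\lim_{t\to\infty}d(\rho(t),\rho'(t))$. Let $Y^\xi$ be the completed metric quotient. The map $(e,\rho)\mapsto(e,\rho(n))_n$ embeds $E\times Y^\xi$ in a pointed ultralimit of $X$, and this ultralimit is isometric to $X$ by cocompactness. The ray starting at time $t$ from the midpoint of $\rho(t)$ and $\rho'(t)$ is an approximate midpoint of $\rho$ and $\rho'$ when $t$ is large. So the image is convex.

Shifting the parameter gives Clifford translations of $Y^\xi$ commuting with $\Gamma$. Hence $Y^\xi=\RR\times Y'$ equivariantly. Since $D_Q(e,\rho)=\lim_tD_Q(e,\rho(t))$, the space $(E\times\RR)\times Y'$ satisfies (1), contradicting maximality.

So $\Gamma$ has no fixed point in $\partial Y$, and by \ref{C1} we may assume that it acts minimally on $Y$. By maximality again, $Y$ has no Euclidean factor.

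We next prove (3). Let $L$ be the closure of the image of $\Gamma_y$ in $\Isom(E)$, and let $\Gamma_y^0\leq\Gamma_y$ be the preimage of $L^0$. The quotient $\Gamma_y/\Gamma_y^0\cong L/L^0$ is amenable because $\Isom(E)$ is an amenable Lie group. The image of $\Gamma_y^0$ is dense in the connected group $L^0$. So $\Gamma_y^0$ is generated by its elements that move a fixed $e\in E$ by less than $\eps$. By (1) and \ref{C5} it is locally virtually nilpotent. This proves (3).

As $\Gamma$ is not amenable, $Y$ is not a point. Split $Y$ equivariantly into non-trivial factors for as long as possible. Each factor is minimal, hence unbounded, so the process stops because $\partial Y$ is finite dimensional. The resulting factors satisfy (2).
\end{proof}

We fix these spaces, and write $o$ for a base point in any of them.

\subsection{Convex functions and random walks}\label{sec.convex}
Let $f$ be a convex Lipschitz function on $Y_i$. We say $\zeta\in\partial Y_i$ is \emph{$f$-positive} if $f$ is unbounded above on a ray to $\zeta$. In that case convexity gives $f(x_n)\to+\infty$ whenever $x_n\to\zeta$, and the set of $f$-positive points is open. Otherwise $f$ is non-increasing on every ray to $\zeta$.

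The splitting argument in the next proof is that of Caprace and Monod \cite[\S3]{CM1}.

\begin{lemma}\label{lem.key}
Let $f$ be a non-constant convex Lipschitz function on $Y_i$. Then every $\Gamma$-orbit in $\partial Y_i$ contains an $f$-positive point. Consequently, there are $g_1,\dots,g_l\in\Gamma$ such that $\max_jf\circ g_j^{-1}$ is proper.
\end{lemma}
\begin{proof}
Suppose some orbit has no $f$-positive point. Let $D_0\subsetneq Y_i$ be a non-empty sublevel set of $f$. Then $\Delta=\bigcap_{g\in\Gamma}\partial(gD_0)$ is non-empty and $\Gamma$-invariant. It is the boundary of a closed convex set, namely of any non-empty sublevel set of $\sum_gp_g\,d(\cdot,gD_0)$ for rapidly decreasing weights $p_g>0$.

Since $\Gamma$ fixes no point of $\Delta$, \ref{C4} shows that a chain of closed convex sets with boundary $\Delta$ has non-empty intersection. This intersection again has boundary $\Delta$. So the collection $\mathcal C$ of minimal such sets is non-empty. Every continuous convex function that is bounded above on some $D\in\mathcal C$ is constant on $D$, since its non-empty sublevel sets in $D$ have boundary $\Delta$. The same reasoning shows that $d(\cdot,D')$ is constant on $D$ for $D,D'\in\mathcal C$. By \cite[II.2.12]{BH}, the convex hull of $D\cup D'$ is the product of $D$ with an interval, and its slices lie in $\mathcal C$.

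A composite of projections $D\to D'\to D''\to D$ has bounded, hence constant, displacement. If it were non-trivial it would translate a line. This is impossible, since the composite of the projections between three parallel lines is the identity \cite[II.2.15]{BH}. Hence $\bigcup\mathcal C$ is convex and splits $\Gamma$-equivariantly as $D\times\mathcal C$. It is dense by minimality, so Proposition~\ref{prop.model}(2) forces $D=Y_i$. Thus $\partial D_0=\partial Y_i$, contradicting \ref{C2}.

For the last statement, finitely many translates of the open set of $f$-positive points cover $\partial Y_i$.
\end{proof}

Given a probability measure $\mu$ on $\Gamma$, we write $w_m=g_1\cdots g_m$ for the random walk with independent increments of law $\mu$.

\begin{prop}\label{prop.expand}
No element of $\calh(Y_i)$ is constant. For every finite $F\subseteq\Gamma$ there is a symmetric finitely supported probability measure $\mu$ with $F\subseteq\supp\mu$, and a constant $c>0$, such that
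\begin{equation}\label{eq.ld}
\Prb\big(d(y,w_mo)\leq d(y,o)+m/2\big)\leq e^{-cm}\qquad\text{for all }y\in Y_i,\ m\geq1.
\end{equation}
\end{prop}
\begin{proof}
If the barycentre of a measure on $\overline{Y_i}$ is constant, then almost every function is affine. This is excluded by \ref{C3}.

Choose $\gamma_n\in\Gamma$ with $\gamma_no\to\zeta\in\partial Y_i$ and $\gamma_n^{-1}o\to\zeta'\in\partial Y_i$. Let $f\in\calh(Y_i)$. By Lemma~\ref{lem.key} there are $\alpha,\beta\in\Gamma$ such that $\alpha\zeta$ and $\beta\zeta'$ are $f$-positive. Taking $g=\alpha\gamma_n\beta^{-1}$ with $n$ large, we see that $\sup_g\,(f(go)+f(g^{-1}o))=\infty$. By the minimax theorem on $\calh(Y_i)$, there is a symmetric finitely supported $\mu$ with $\sum_g\mu(g)f(go)\geq2$ for all $f\in\calh(Y_i)$. Adding a small mass on $F\cup F^{-1}$ and renormalising keeps this sum at least $1$.

Now $d(y,w_jo)-d(y,w_{j-1}o)=h_{w_{j-1}^{-1}y}(g_jo)$ is bounded and has conditional expectation at least $1$. Azuma's inequality gives \eqref{eq.ld}.
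\end{proof}

By Kingman's theorem and \eqref{eq.ld}, $d(o,w_mo)/m$ converges almost surely to a constant $\ell>0$. Hence $w_mo$ converges almost surely to a point of $\partial Y_i$ \cite[Theorem~2.1]{KM}.

\subsection{The boundary}\label{sec.omega}
Using \ref{B1}, fix a $\Gamma$-boundary
\[\Omega\subseteq\calh(Y_1)\times\dots\times\calh(Y_r).\]
We write its points as $f=(f_1,\dots,f_r)$. From now on, ellipticity refers to the action on $Y$.

\begin{lemma}\label{lem.tuple}
There are a finite set $S\subseteq\Omega$ and a point $y_0\in Y$ such that the elliptic elements of $\Gamma_S$ all fix $y_0$ and form a subgroup containing $[\Gamma_S,\Gamma_S]$. Consequently, $\Gamma$ acts faithfully on $\Omega$. Moreover, for each open $U\subseteq\Omega$, the group $\Gamma_U$ is amenable, and its elliptic elements form a subgroup which contains $[\Gamma_U,\Gamma_U]$ and fixes a point of $Y$.
\end{lemma}
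\begin{proof}
By Proposition~\ref{prop.expand} and Lemma~\ref{lem.key}, there is a finite $S\subseteq\Omega$ such that each $\varphi_i=\max_{f\in S}f_i$ is proper. Let the $i$th coordinate of $y_0$ be the circumcentre of the set of minima of $\varphi_i$. An element of $\Gamma_S$ changes each $f_i$, for $f\in S$, by an additive constant. These constants define a homomorphism $\Gamma_S\to\RR^{r|S|}$. Elliptic elements lie in its kernel. The kernel preserves each $\varphi_i$, so it fixes $y_0$.

Thus $\Gamma_S$ is amenable by Proposition~\ref{prop.model}(3), and so the kernel of the action on $\Omega$ is trivial. Every open $U$ contains a translate of $S$ by Lemma~\ref{lem.bdy}(1), which gives the rest.
\end{proof}

\section{\texorpdfstring{$C^\ast$}{C*}-simplicity}\label{sec.simple}

In this section we prove that $\Omega$ is topologically free. Section~\ref{sec.finite} bounds the orders of finite subgroups. Section~\ref{sec.torsion} reduces the problem to torsion elements. Section~\ref{sec.entropy} shows that a torsion element fixing an open set violates the bound.

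\subsection{Finite subgroups}\label{sec.finite}
Let $H\trianglelefteq G$ be the centraliser of $G^0$, that is, the kernel of the adjoint representation. The group $H^0$ is central in $G^0$ and has no non-trivial compact subgroup, so $H^0\cong\RR^q$ for some $q$. A compact subgroup of the totally disconnected group $H/H^0$ lies in a compact open subgroup, and an extension of a compact group by a vector group splits. Therefore:
\begin{itemize}
\item[($\ast$)] every compact subgroup of $H$ lies in an open subgroup $\RR^q\times K$ of $H$, with $K$ profinite.
\end{itemize}
Fix $x_0\in X$. Part (2) of the next lemma is in the spirit of the angle rigidity of Caprace and Monod \cite{CM1}.

\begin{lemma}\label{lem.finite}
There is $C>0$ such that the following hold for all finite $Q\subseteq\Gamma\cap H$.
\begin{enumerate}
\item If $\inf_XD_Q=0$, then $\langle Q\rangle$ is finite-by-$\ZZ^l$ for some $l\leq q$.
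\item If $\langle Q\rangle$ is finite, then $\log|\langle Q\rangle|\leq C(1+D_Q(x_0))$.
\end{enumerate}
\end{lemma}
\begin{proof}
(1) By cocompactness there are $G$-conjugates $Q_j$ of $Q$ and a point $p\in X$ with $D_{Q_j}(p)\to0$. By properness the $Q_j$ eventually lie in any neighbourhood of the compact group $H_p$. By ($\ast$), $\langle Q\rangle$ is conjugate to a discrete subgroup of some $\RR^q\times K$.

(2) We claim there is $C'$ such that, whenever $Q\subseteq H$ generates a finite group and $x\in X$, this group fixes a point within $1+C'D_Q(x)$ of $x$. The group then moves $x$ by at most $2+2C'D_Q(x)$. So (2) follows from the exponential bound on the growth of $\Gamma x_0$.

Suppose the claim fails. Then there are $Q_j$ and $x_j$ such that the nearest fixed point $p_j$ of $\langle Q_j\rangle$ to $x_j$ is at distance $R_j\geq1$, and $D_{Q_j}(x_j)/R_j\to0$. Let $z_j\in[p_j,x_j]$ be at distance $1$ from $p_j$. By convexity $D_{Q_j}(z_j)\to0$. Conjugating and passing to a subsequence, we may assume $p_j\to p$ and $z_j\to z$.

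Choose an open subgroup $\RR^q\times K$ containing $H_p$. For large $j$ it contains the finite group $\langle Q_j\rangle$, which therefore lies in $K$. Let $K'$ be an open normal subgroup of $K$ moving $z$ by at most $1/4$. As $D_{Q_j}(z)\to0$, for large $j$ the set $Q_j$ lies in the open subgroup $K'K_z$. So the $\langle Q_j\rangle$-orbit of $z$ stays within $1/4$ of $z$. Its circumcentre is a fixed point at distance at most $R_j-3/4+d(z_j,z)<R_j$ from $x_j$, a contradiction.
\end{proof}

\subsection{Finding torsion}\label{sec.torsion}
Let $N\trianglelefteq\Gamma$ consist of the elements of $\Gamma\cap H$ that act trivially on $E$. The quotient $\Gamma/N$ is linear over $\RR$.

\begin{prop}\label{prop.torsion}
If $\Omega$ is not topologically free, then $N_U$ contains a non-trivial element of finite order for some open $U$.
\end{prop}
\begin{proof}
\textbf{Step 1:} \emph{$N_U\neq1$ for some open $U$.} This step is modelled on the proof of \cite[Theorem~1.4]{BKKO}. Suppose not, and let $1\neq a\in\Gamma_U$. If $b\in N$ and $bU\cap U\neq\emptyset$, then $[a,b]\in N_{U\cap bU}$, so $b$ commutes with $a$.

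The $\Gamma$-translates of a minimal closed $N$-invariant subset of $\Omega$ have dense union. So some such subset $M$ meets $U$, and $M\subseteq b_1U\cup\dots\cup b_lU$ for some $b_j\in N$. For any $b\in N$ the set $bU$ meets $M$, and hence meets some $b_jU$. Thus $C_N(a)$ has finite index in $N$. It follows that $[a,b]$ has a finite $N$-conjugacy class for all $b\in N$. The elements of $N$ with finite $N$-conjugacy class form an amenable normal subgroup of $\Gamma$, which must be trivial. So $a$ lies in $Z=C_\Gamma(N)$.

The normal subgroup $Z$ has trivial amenable radical and meets $N$ trivially. So it is linear, and $C^\ast$-simple by \ref{B3}. For $f\in\Omega$ let $Z_f^0=\bigcup_{V\ni f}Z_V$, with $V$ open. This group is amenable by Lemma~\ref{lem.tuple}. Cover $\Omega$ by finitely many translates $g_jU$. Every conjugate of $Z_f^0$ contains one of the elements $g_jag_j^{-1}\in Z$, contradicting \ref{B4}.

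\smallskip\noindent
\textbf{Step 2:} \emph{some $N_U$ contains a non-trivial elliptic element.} If some $N_U$ is non-abelian, this follows from Lemma~\ref{lem.tuple}. So suppose they are all abelian, and let $1\neq a\in N_U$.

Assume $a$ is not elliptic on $Y_i$. Its displacement function is not constant, as $Y_i$ has no Euclidean factor \cite[II.6.15]{BH}. By Lemma~\ref{lem.key}, there is a finite set $Q$ of conjugates $g_jag_j^{-1}$ such that $D_Q$ is proper on $Y_i$. By Lemma~\ref{lem.bdy}(1), some $gU$ meets every $g_jU$. Then $gag^{-1}$ commutes with $Q$, so it preserves $D_Q$ and is elliptic on $Y_i$. This contradiction shows that $a$ is elliptic on every factor.

\smallskip\noindent
\textbf{Step 3.} Let $A_U$ be the group of elliptic elements of $N_U$. It fixes a point of $E\times Y$. By Proposition~\ref{prop.model}(1) and Lemma~\ref{lem.finite}(1), its finitely generated subgroups are finite-by-$\ZZ^l$ with $l\leq q$. If the proposition fails, then every $A_U$ is torsion-free abelian of rank at most $q$.

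Choose $U$ for which this rank is maximal, and let $1\neq a\in A_U$. If $V$ is an open subset of a translate $hU$, then $A_{hU}\leq A_V$ have equal rank. So every element of $A_V$ has a non-zero power in $A_{hU}$. Given $g\in\Gamma$, choose $h$ such that $hU$ meets both $U$ and $gU$. Then a non-zero power of $a$ lies in $A_{hU}$, and a further power lies in $A_{gU}$. Finitely many translates $gU$ cover $\Omega$, so a non-zero power of $a$ acts trivially on $\Omega$. This contradicts faithfulness.
\end{proof}

\subsection{An entropy estimate}\label{sec.entropy}
Let $\mu$ be given by Proposition~\ref{prop.expand} for $Y_1$. Let $\xi=\lim w_mo\in\partial Y_1$ and let $\nu$ be its law. The measure $\nu$ is quasi-invariant under $\langle\supp\mu\rangle$. Neither $\xi$ nor $\nu$ changes if we replace $\mu$ by a convolution power. We write $\Ent$ for Shannon entropy and $I$ for mutual information, and compute with them in the manner of Kaimanovich and Vershik \cite{KV}.

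\begin{lemma}\label{lem.entropy}
Let $a\in\supp\mu$ have finite order, and suppose that $a$ does not fix $\nu$-almost every point. After replacing $\mu$ by a convolution power, there is $c_0>0$ such that, for every finite subgroup $\Lambda\leq\Gamma$ and every $n$,
\[\Ex\log|\Lambda\xi|\ \geq\ c_0\sum_{m=0}^{n-1}\Prb(w_maw_m^{-1}\in\Lambda).\]
\end{lemma}
\begin{proof}
We regard the orbit $\Lambda\xi$ as a random variable and put
\[\mathcal I(\Lambda)=I(\xi;g_1\mid\Lambda\xi)=\Ent(g_1\mid\Lambda\xi)-\Ent(g_1\mid\xi)\geq0.\]
This is non-decreasing in $\Lambda$, since a larger orbit carries less information.

By the Markov property, $I(\xi;w_p\mid\langle a\rangle\xi)=I(\xi;g_1,\dots,g_p\mid\langle a\rangle\xi)$. As $\xi$ is a function of the increments, this tends to $\Ent(\xi\mid\langle a\rangle\xi)$ when $p\to\infty$. The limit is positive, because $\nu$ is quasi-invariant under $a$ and $a$ moves a set of positive measure. So after passing to a convolution power we have $c_0:=\mathcal I(\langle a\rangle)>0$.

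Conditionally on $g_1,\dots,g_m$, the pair $(w_m^{-1}\xi,g_{m+1})$ has the law of $(\xi,g_1)$, and $w_m^{-1}\Lambda\xi$ is the orbit of $w_m^{-1}\xi$ under $w_m^{-1}\Lambda w_m$. The chain rule gives
\[\Ex\log|\Lambda\xi|\geq\Ent(\xi\mid\Lambda\xi)\geq I(\xi;g_1,\dots,g_n\mid\Lambda\xi)=\sum_{m=0}^{n-1}\Ex\,\mathcal I(w_m^{-1}\Lambda w_m).\]
Finally, $\mathcal I(w_m^{-1}\Lambda w_m)\geq c_0$ whenever $w_maw_m^{-1}\in\Lambda$.
\end{proof}

\begin{thm}\label{thm.free}
The boundary $\Omega$ is topologically free. In particular, $\Gamma$ is $C^\ast$-simple.
\end{thm}
\begin{proof}
Suppose not, and let $1\neq a\in N_U$ have finite order, as in Proposition~\ref{prop.torsion}. By faithfulness, $a$ acts non-trivially on some factor, say $Y_1$. Its displacement function there is non-constant. So by Lemma~\ref{lem.key}, finitely many conjugates $\gamma_ja\gamma_j^{-1}$ have no common fixed point in $\partial Y_1$. Let $S$ and $y_0$ be as in Lemma~\ref{lem.tuple}, and let $F_0$ be given by Lemma~\ref{lem.bdy}(1) for $U$ and $l=|S|$.

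Choose $\mu$ as in Proposition~\ref{prop.expand} for $Y_1$, with support containing $a$, $F_0$, and the $\gamma_j$. By quasi-invariance, $a$ does not fix $\nu$-almost every point. If $gS\subseteq U$, then $a$ is an elliptic element of $\Gamma_{gS}$, so it fixes $gy_0$. Write $w_m^{-1}=g_m^{-1}w_{m-1}^{-1}$ and condition on $w_{m-1}$. With $\eta=\min_{F_0}\mu>0$ we obtain
\begin{equation}\label{eq.eta}
\Prb(a\text{ fixes }w_m^{-1}y_0)\geq\eta\qquad\text{for all }m\geq1.
\end{equation}
We now pass to the convolution power given by Lemma~\ref{lem.entropy}. This preserves \eqref{eq.eta}.

Let $A\subseteq\partial Y_1$ be the fixed point set of $a$, and let $\xi'$ have law $\nu$ and be independent of the walk. We claim that
\begin{equation}\label{eq.tail}
\Prb(a\text{ fixes }w_m^{-1}y_0\text{ and }w_m^{-1}\xi'\notin A)\to0.
\end{equation}
Since $\mu$ is symmetric, this probability is the expectation of
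\[1_{\{aw_my_0=w_my_0\}}\,\big(1-w_m\nu(A)\big).\]
By martingale convergence, $w_m\nu(A)\to1_A(\xi)$ almost surely. If $a$ fixes $w_my_0$ for infinitely many $m$, then $\xi\in A$. So the integrand tends to $0$ almost surely, which proves \eqref{eq.tail}.

Choose $L$ such that $a_m=w_maw_m^{-1}$ always moves $x_0$ by at most $Ln$ when $m<n$. Let $Q_n$ be the finite set of conjugates of $a$ that fix $y_0$ and move $x_0$ by at most $Ln$, and put $\Lambda_n=\langle Q_n\rangle\leq N$. This group fixes a point of $E\times Y$, so it is finite-by-$\ZZ^l$ by Lemma~\ref{lem.finite}(1). It is generated by torsion elements, so it is finite. Lemma~\ref{lem.finite}(2) now gives
\begin{equation}\label{eq.upper}
\log|\Lambda_n|\leq C(1+Ln).
\end{equation}

Fix $M\geq1$, and let $\xi_1,\dots,\xi_M$ be the limits of $M$ independent walks. Let $\Lambda_n^j$ be the pointwise stabiliser of $\xi_1,\dots,\xi_{j-1}$ in $\Lambda_n$. Then $|\Lambda_n|\geq\prod_{j=1}^M|\Lambda_n^j\xi_j|$. The group $\Lambda_n^j$ is independent of the $j$th walk $(w_m)$. For $m<n$ it contains $a_m$ whenever $a$ fixes $w_m^{-1}y_0$ and $w_m^{-1}\xi_1,\dots,w_m^{-1}\xi_{j-1}\in A$. By \eqref{eq.eta} and \eqref{eq.tail}, this has probability at least $\eta-o(1)$ as $m\to\infty$.

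Applying Lemma~\ref{lem.entropy} conditionally on $\xi_1,\dots,\xi_{j-1}$, and summing over $j$, we get
\[\liminf_{n\to\infty}\frac{\log|\Lambda_n|}{n}\geq c_0\eta M.\]
The constants $c_0$, $\eta$, $C$, and $L$ do not depend on $M$, so this contradicts \eqref{eq.upper}. The last statement follows from \ref{B2}.
\end{proof}

\section{Selflessness}\label{sec.selfless}

In Section~\ref{sec.random} we construct a large family of elements that play an approximate game of ping-pong. In Section~\ref{sec.operator} we use it to verify Proposition~\ref{prop.ozawa}. The argument is modelled on Ozawa's property $\mathrm P_{\mathrm{PHP}}$ \cite{Oz}. The difference is that we do not need an attracting set to be disjoint from its own translates. The corresponding terms are dealt with by averaging on $\Omega$.

\subsection{Random elements in general position}\label{sec.random}
Fix $\delta>0$ and a finite symmetric set $F\subseteq\Gamma$ containing $1$. By Theorem~\ref{thm.free} there is $f^0\in\Omega$ fixed by no element of $F\setminus\{1\}$. So we can choose $\eta>0$ and a finite set $P$ of pairs $(i,p)$, with $p\in Y_i$, such that the open sets
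\[W_t=\{f\in\Omega: |f_i(p)-f_i^0(p)|<t\eta\text{ for all }(i,p)\in P\}\]
satisfy $aW_2\cap W_2=\emptyset$ for all $a\in F\setminus\{1\}$.

Let $\kappa$ be given by Lemma~\ref{lem.bdy}(2) for $W_1$ and $\delta$, and put $K=\supp\kappa$. Let $\mu$ be given by Proposition~\ref{prop.expand} for $Y_1$, with $K^{-1}FK\subseteq\supp\mu$. Write $|g|=d(o,go)$ for the displacement in $Y_1$. All implied constants may depend on these choices, but not on $m$.

Let $m$ be large and put $n=m^4$. Take independent random elements $s_j$, for $j\in\{\pm1,\dots,\pm n\}$, each of law $\kappa\ast\mu^{\ast m}$. Put
\[t_j=s_js_{-j}^{-1},\qquad C_\rho(s)=\{y\in Y_1:d(y,so)\leq d(y,o)-\rho\},\qquad C_j=C_{m/6}(s_j).\]
Note that $t_{-j}=t_j^{-1}$.

\begin{prop}\label{prop.random}
There are a constant $k$ and numbers $\eps_m\to0$ with the following property. With probability tending to $1$, there is a set of indices $J=-J$ with $|J|\geq n$ such that:
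\begin{enumerate}
\item for every $x\in Y_1$, at most $k$ indices $j\in J$ have $x\in C_j$, and at most $k$ have $t_jx\notin C_j$;
\item for every $x\in Y_1$, at most $\eps_mn$ indices $j\in J$ have $t_jx\in C_j\cap FC_i$ for some $i\in J\setminus\{j\}$;
\item for every $f\in\Omega$, at most $4\delta n$ indices $j\in J$ have $t_jf\notin W_2$.
\end{enumerate}
\end{prop}
\begin{proof}
\textbf{Step 1: a single point.} Let $s=uw$, where $u$ has law $\kappa$ and $w$ has law $\mu^{\ast m}$. For $y\in Y_1$ we have
\[d(y,so)=d(u^{-1}y,wo),\qquad d(sy,so)=d(y,o),\qquad d(sy,o)\geq d(y,w^{-1}o)-|u|.\]
Since $w^{-1}$ has the same law as $w$, \eqref{eq.ld} gives, for large $m$ and all $y$,
\[\Prb(y\in C_0(s))\leq e^{-cm},\qquad\Prb(sy\notin C_{m/3}(s))\leq e^{-cm}.\]
We call the following events \emph{bad for $y$}:
\[y\in C_0(s_j);\qquad t_jy\notin C_{m/3}(s_j);\qquad t_jy\in FC_0(s_i),\ \text{ where }|i|\neq|j|.\]
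The \emph{support} of such an event is $\{|j|\}$ in the first two cases, and $\{|i|,|j|\}$ in the third. There are at most $8n^2$ bad events. Each has probability at most $|F|e^{-cm}$: condition on $s_{-j}$ in the second case and on $t_j$ in the third. Events with pairwise disjoint supports are independent.

\smallskip\noindent
\textbf{Step 2: all points.} The condition $gx\in C_\rho(s)$ says that
\[h_x(g^{-1}so)-h_x(g^{-1}o)\leq-\rho.\]
For the $g$ and $s$ that occur above, it involves only the restriction of $h_x$ to a ball of radius $O(m)$. Lemma~\ref{lem.net} gives a deterministic set $\Sigma$, of size $e^{O(m)}$, which approximates all these restrictions to within $m/12$.

The probability that $k_0$ bad events with pairwise disjoint supports occur for some $y\in\Sigma$ is at most
\[|\Sigma|\,\big(8n^2|F|e^{-cm}\big)^{k_0}.\]
We fix a constant $k_0$ so large that this tends to $0$, and assume from now on that no such family occurs.

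Let $x\in Y_1$ be approximated by $y\in\Sigma$. Take a maximal family of bad events for $y$ that occur and have pairwise disjoint supports. Let $I_x$ be the set of indices whose absolute value lies in one of these supports. Then $|I_x|\leq k:=4k_0$. By maximality and the choice of $\Sigma$:
\begin{enumerate}[(a)]
\item if $x\in C_j$ or $t_jx\notin C_j$, then $j\in I_x$;
\item if $t_jx\in FC_i$ and $|i|\neq|j|$, then $i\in I_x$ or $j\in I_x$.
\end{enumerate}
Statement (a) gives (1), for any $J$.

\smallskip\noindent
\textbf{Step 3: separating the sets $C_j$.} For $i\neq j$, write $i\sim j$ if $C_j\cap FC_i\neq\emptyset$. This relation is symmetric, and $\theta=\Prb(i\sim j)$ does not depend on the pair. We claim that $\theta\to0$ as $m\to\infty$.

Let $a\in F$ and let $p$ be the midpoint of $[s_jo,as_io]$. If $y\in C_j\cap aC_i$, then $d(y,p)\leq d(y,o)-m/6+|a|$ by convexity. Hence $d(o,p)\geq m/6-|a|$. On the other hand, the $\CAT(0)$ inequality gives
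\[d(o,p)^2\leq\tfrac12|s_j|^2+\tfrac12|as_i|^2-\tfrac14|s_j^{-1}as_i|^2.\]
Both $|s_j|/m$ and $|as_i|/m$ tend to $\ell$ in probability. As $\mu$ is symmetric and $K^{-1}FK\subseteq\supp\mu$, the law of $s_j^{-1}as_i$ is bounded by a constant multiple of $\mu^{\ast(2m+1)}$. So $|s_j^{-1}as_i|/m\to2\ell$ in probability. Thus $d(o,p)/m\to0$ in probability, which proves the claim.

Put $\eps'=\sqrt\theta+1/m$. Discard the pair $\pm j$ if $j\sim-j$, or if one of $\pm j$ has more than $\eps'n$ neighbours. By Markov's inequality, this happens with probability at most $\theta+4\sqrt\theta$. So, with probability tending to $1$, the set $J$ of remaining indices has at least $n$ elements.

If $i,j\in J$ are distinct and $t_jx\in C_j\cap FC_i$, then $i\sim j$, and so $|i|\neq|j|$. By (b), either $j\in I_x$ or $j$ is a neighbour of an element of $I_x\cap J$. There are at most $k+k\eps'n$ such $j$. This proves (2).

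\smallskip\noindent
\textbf{Step 4: averaging on $\Omega$.} We first approximate $\Omega$ by a finite set, using Maurey's empirical method. There are $e^{O(m)}$ possible values $t$ of the $t_j$. For each of them and each $(i,p)\in P$, consider the functional
\[f_i\mapsto(tf_i)(p)=f_i(t^{-1}p)-f_i(t^{-1}o)\]
on $\calh(Y_i)$. It is affine, is bounded by $d(o,p)$, and depends only on the restriction of $f_i$ to a ball of radius $O(m)$.

Sample $O(m)$ independent points of $\overline{Y_i}$ from a measure with barycentre $f_i$. By Hoeffding's inequality and a union bound, with positive probability their average agrees with $f_i$ to within $\eta/4$ on all of these functionals. By Lemma~\ref{lem.net}, we may replace each sample by one of $e^{O(m^2)}$ fixed functions, at the cost of a further $\eta/8$. This leaves $e^{O(m^3)}$ possible averages. Hence there is a deterministic set $\Omega_0\subseteq\Omega$, of size $e^{O(m^3)}$, such that every $f\in\Omega$ agrees with some $f'\in\Omega_0$ to within $\eta$ on all of the functionals. In particular, $t_jf'\in W_1$ implies $t_jf\in W_2$.

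Fix $f'\in\Omega_0$. The events $t_jf'\notin W_1$, for $1\leq j\leq n$, are independent. Each has probability at most $\delta$, because the leftmost factor of $t_j$ has law $\kappa$ and is independent of the others. By Hoeffding's inequality, the probability that more than $2\delta n$ of them occur is at most $e^{-2\delta^2n}$. The same holds for the negative indices. Since $n=m^4$, a union bound over $\Omega_0$ proves (3).
\end{proof}

\subsection{Proof of Theorem~\ref{thm.main}}\label{sec.operator}
We use the Schur test in the following form. Let $V_j$ be operators on $\ell^2(\Gamma)$ induced by partial bijections of $\Gamma$. If each point lies in at most $\alpha$ domains and at most $\beta$ ranges, then $\|\sum_jV_j\|\leq\sqrt{\alpha\beta}$. We say such a family has \emph{type} $(\alpha,\beta)$.

\begin{proof}[Proof of Theorem~\ref{thm.main}]
Fix an outcome as in Proposition~\ref{prop.random}. For $j\in J$ put
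\[D_j=\{x\in\Gamma: xo\in C_j\text{ and }xo\notin FC_i\text{ for all }i\in J\setminus\{j\}\}.\]
Let $P_j$ be the projection onto $\ell^2(D_j)$, and define
\[T=|J|^{-1/2}\sum_{j\in J}P_j\lambda(t_j).\]
Points of $C_j$ are at distance at least $m/6$ from $o$. So $T^\ast\delta_a=0$ for all $a\in F$ once $m$ is large.

For $a\in F$ and $i\neq j$ we have $D_i\cap aD_j=\emptyset$. Therefore
\[T^\ast\lambda(a)T=\frac1{|J|}\sum_{j\in J}\lambda(t_j)^\ast P_j\lambda(a)P_j\lambda(t_j).\]
If $a=1$, this is multiplication by the proportion of $j\in J$ with $t_jx\in D_j$. So $\|T\|\leq1$, and $\|T^\ast T-1\|\leq k/n+\eps_m$ by (1) and (2).

If $a\neq1$, the $j$th summand is induced by a restriction of $x\mapsto t_j^{-1}at_jx$. Put $B_j=\{x\in\Gamma:t_jxf^0\notin W_2\}$. Since $aW_2\cap W_2=\emptyset$, this map sends the complement of $B_j$ into $B_j$. By (3), each point lies in at most $4\delta n$ of the $B_j$. Cutting the $j$th summand along $B_j$, we obtain two families, of types $(4\delta n,|J|)$ and $(|J|,4\delta n)$. Hence $\|T^\ast\lambda(a)T\|\leq4\sqrt\delta$.

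Finally, since $t_{-j}=t_j^{-1}$,
\[|J|^{1/2}(T+T^\ast)-\sum_{j\in J}\lambda(t_j)=\sum_{j\in J}\big(P_j\lambda(t_j)+\lambda(t_j)P_{-j}-\lambda(t_j)\big).\]
Write $y=t_jx$, so that $x=t_{-j}y$. The $j$th summand sends $\delta_x$ to $\delta_y$ if both $y\in D_j$ and $x\in D_{-j}$. It sends $\delta_x$ to $-\delta_y$ if neither holds, and to $0$ otherwise. The first case gives a family of type $(1,1)$. By (1) and (2), the second case divides into three families:
\begin{itemize}
\item $yo\notin C_j$ and $xo\notin C_{-j}$, of type $(k,k)$;
\item $yo\in C_j$, of type $(\eps_mn,k)$;
\item $yo\notin C_j$ and $xo\in C_{-j}$, of type $(k,\eps_mn)$.
\end{itemize}
It follows that
\[\operatorname{dist}(T+T^\ast,C^\ast_r(\Gamma))\leq\frac{1+k+2\sqrt{k\eps_mn}}{\sqrt n},\]
which tends to $0$ as $m\to\infty$.

Now let $F$ exhaust $\Gamma$ and let $\delta\to0$, choosing $m$ sufficiently large each time. The resulting operators satisfy the hypotheses of Proposition~\ref{prop.ozawa}. So $C^\ast_r(\Gamma)$ is selfless.
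\end{proof}

\section{Lattices and a counterexample}\label{sec.examples}

In this section we deduce Corollary~\ref{cor.lattices} and construct the complex of Theorem~\ref{thm.example}.

\subsection{Lattices in products}

\begin{proof}[Proof of Corollary~\ref{cor.lattices}]
By the geometric Borel density theorem \cite[Theorem~2.4]{CM2}, $\Gamma$ and its finite index subgroups act on $Z$ minimally and without fixed point at infinity. So the amenable radical of $\Gamma$ acts trivially on $Z$ \cite[Corollary~1.10]{CL}. Conversely, the kernel $K$ of the action on $Z$ is discrete in $\Isom(\EE^n)$, and hence amenable. Thus $K$ is the amenable radical. Theorem~\ref{thm.main}, applied to $\EE^n\times Z$, gives the equivalence of (1), (2), and (3).

Now suppose that $Z$ is irreducible and $\Gamma$ is finitely generated. A group acting on $Z$ faithfully, minimally, and without fixed point at infinity is not a non-trivial direct product \cite[Theorem~1.10]{CM1}. So (1) implies (4).

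Conversely, suppose $K\neq1$. The lattice $\Gamma$ preserves no proper affine subspace of $\EE^n$, since there is no finite $\Isom(\EE^n)$-invariant measure on the space of such subspaces. The minimal $K$-invariant affine subspaces are parallel, and their union is a $\Gamma$-invariant affine subspace. So $\EE^n=\EE^l\times\EE^{n-l}$ equivariantly, where $l\geq1$ and $K$ acts cocompactly on $\EE^l$ and trivially on $\EE^{n-l}$.

The translations in $K$ form a normal subgroup $A\cong\ZZ^l$ of $\Gamma$, on which $\Gamma$ acts through a finite group. Its centraliser $\Gamma_0$ has finite index and acts on $\EE^l$ by translations. As $\Gamma_0$ is finitely generated, there is a homomorphism $\phi\colon\Gamma_0\to\ZZ$ which is non-zero on some $a\in A$. Then $\langle a\rangle\times\ker\phi$ has finite index in $\Gamma$. The group $\ker\phi$ is infinite since $\Gamma$ is not amenable, so (4) fails.
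\end{proof}

\subsection{A two-dimensional example}
Let $\calt$ be the $3$-regular tree, with its edges coloured so that all three colours appear at each vertex. An automorphism induces a permutation of the colours at each vertex. Let $\Gamma$ be the group of automorphisms for which all but finitely many of these permutations are even. Le Boudec showed that $\Gamma$ is finitely generated, has trivial amenable radical, and is not $C^\ast$-simple \cite{LB1,LB2}.

Let $M$ be the group of finitely supported functions from the vertices of $\calt$ to $\ZZ/2$. Let $c(g)\in M$ be the indicator function of the set of $gv$ such that $g$ induces an odd permutation at $v$. Then $c(gh)=c(g)+gc(h)$. So, as in \cite{LB3}, $\Gamma$ acts on $M$ by $g\cdot\sigma=g\sigma+c(g)$. Only three elements fix a given vertex and have $c(g)=0$.

\begin{proof}[Proof of Theorem~\ref{thm.example}]
Let $X$ be the quotient of $\calt\times[1,\infty)\times M$ by the relation
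\[(y,t,\sigma)\sim(y,t,\sigma')\iff\sigma-\sigma'\text{ is supported in }\{v:d(v,y)\leq t\}.\]
Cut each unit square $e\times[n,n+1]$ along its two diagonals. Each set $\{(y,t):d(v,y)\leq t\}$ is then a subcomplex. So $X$ is a locally finite complex of isometric right-angled triangles.

The group $\Gamma$ acts on $X$ by $g(y,t,\sigma)=(gy,t,g\cdot\sigma)$. If $g$ fixes a given vertex of $X$, then it fixes the corresponding $y\in\calt$, and $c(g)$ is supported in a fixed ball about $y$. This leaves finitely many possibilities for $g$. So the action is proper.

Increasing $t$ defines a semiflow on $X$, which pushes any compact set into the contractible sheet $\sigma=0$. So $X$ is connected and simply connected. By \cite[II.4.1, II.5.6]{BH}, it remains to show that vertex links contain no embedded cycle of length less than $2\pi$.

At the centre of a square, the link is a complete bipartite graph with edges of length $\pi/2$, as required.

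Now consider a vertex over $(v,n)$. For $i=1,2,3$, let $A_i\leq M$ consist of the functions supported on the vertices at distance exactly $n$ from $v$ in the $i$th direction. Put $A=A_1\oplus A_2\oplus A_3$. Say a vertex of the link has \emph{level} $j$ if it makes an angle $j\pi/4$ with the upward vertical. The link has:
\begin{itemize}
\item one vertex at level $0$;
\item one vertex at level $1$ for each $i$;
\item one vertex at level $2$ and one at level $3$, for each $i$ and each coset of $A_i$ in $A$;
\item one vertex at level $4$ for each element of $A$.
\end{itemize}
Edges have length $\pi/4$ and join consecutive levels. Levels $0$ to $3$ form a tree, and a vertex at level $4$ is joined to the three cosets containing it. If $n=1$, then levels $3$ and $4$ are absent and the link is a tree.

Every embedded cycle visits level $4$. If it also visits level $0$, it has at least $8$ edges. If it visits level $1$ but not level $0$, it contains a path of $4$ edges between the level $3$ vertices of two distinct cosets of the same $A_i$. These have no common neighbour, so again there are at least $8$ edges. Otherwise the cycle alternates between levels $3$ and $4$. Having $4$ or $6$ edges would then give a vanishing sum of two or three non-zero elements from distinct summands of $A$, which is impossible. Hence $X$ is $\CAT(0)$.
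\end{proof}

\section{Some questions}

The complex of Theorem~\ref{thm.example} has unbounded valence. Our proof of Lemma~\ref{lem.finite} uses the cocompact action of $G$, and not just the resulting bound on the geometry of $X$. So we do not know the answer to the following.

\begin{question}
Does Theorem~\ref{thm.main} hold for every proper $\CAT(0)$ space in which each ball of radius $2$ is covered by a uniformly bounded number of unit balls?
\end{question}

Section~\ref{sec.selfless} produces large families of elements with bounded overlaps. This falls short of a ping-pong table.

\begin{question}
Can Proposition~\ref{prop.random} be refined to give a non-abelian free subgroup, or a free subsemigroup of rank two, in every non-trivial $\CAT(0)$ group with trivial amenable radical?
\end{question}

\end{document}
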